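\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{fact}[theo]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\PP{\mathbb P}
\newcommand\EE{\mathbb E}
\newcommand\G{\Gamma}
\newcommand\g{\gamma}
\newcommand\La{\Lambda}
\newcommand\la{\lambda}
\newcommand\cO{\mathcal O}
\newcommand\cM{\mathcal M}
\newcommand\SO{\mathrm{SO}}
\newcommand\SU{\mathrm{SU}}
\newcommand\SL{\mathrm{SL}}
\newcommand\Card{\operatorname{Card}}
\newcommand\us{\underline s}

\title[Groups generated by matrices of denominator $n$]{Arithmeticity of the groups generated by rotations of denominator $n$}
\author{Claude}
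\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $q$ be a positive definite ternary quadratic form over $\Z$. We prove that a subgroup of $\SO(q,\Q)$ is $S$-arithmetic as soon as it has $N^{1+\varepsilon}$ elements of denominator at most $N$, for arbitrarily large $N$. The exponent $1$ is optimal; the whole group has exponent $2$. We also prove that, for $N$ large, any $N^{3/4+\varepsilon}$ matrices with distinct prime denominators at most $N$ generate an $S$-arithmetic group, unless they preserve a line. The strategy is to show, by an entropy estimate, that few matrices with many denominators produce many matrices with one denominator, and then to count rectangles in a product of trees with the Ramanujan bound. As an application we obtain a converse to the existence and equidistribution theorem for rational rotations: any choice of one matrix of each large odd denominator generates a subgroup of finite index of $\SO_3(\Q)$.
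\end{abstract}
\maketitle

\section{Introduction}

The denominator of a rational matrix $\g$ is the least positive integer $n$ for which $n\g$ is integral. Two questions can be asked about a subgroup $\La$ of $\SO_3(\Q)$:
\begin{itemize}
\item For which $n$ does $\La$ contain a matrix of denominator $n$?
\item How do these matrices spread in $\SO_3(\R)$ as $n$ grows?
\end{itemize}
For the whole group, only odd denominators occur, and adelic mixing gives the answer:

\begin{theo}[A. Guilloux {\cite[\S 5.3]{Gu}}]\label{the:gu}
The group $\SO_3(\Q)$ contains matrices of denominator $n$ for every odd $n$. They equidistribute in $\SO_3(\R)$ as $n$ tends to infinity.
\end{theo}

The proof rests on the fact that $\SO_3(\Q)$ is a lattice in the adelic group. It gives no information on subgroups of infinite index. We show here that the existence statement alone forces a subgroup to have finite index, and we find the exact growth rate above which a subgroup must be arithmetic.

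\subsection{One matrix of each denominator}

\begin{theo}\label{the:converse}
For every sufficiently large odd integer $n$, choose a matrix $\g_n\in\SO_3(\Q)$ of denominator $n$. Whatever the choices, the group $\La$ generated by the $\g_n$ has finite index in $\SO_3(\Q)$.

Moreover, the matrices of denominator $n$ in $\La$ equidistribute in $\SO_3(\R)$ as $n$ tends to infinity through odd values.
\end{theo}

There are about $n$ matrices of denominator $n$, and we keep only one. No relation between the $\g_n$ is assumed. There is also a version with finitely many matrices, valid for every ternary form. Fix a positive definite quadratic form $q$ on $\Z^3$, and let $\Omega\subset\SO(q,\Q)$ be the kernel of the spinor norm.

\begin{defi}
A subgroup $\La$ of $\SO(q,\Q)$ is \emph{arithmetic} if it is infinite and $\La\cap\Omega$ is commensurable with $\SO(q,\Z[1/\Sigma])\cap\Omega$, where $\Sigma$ is the set of primes $p$ such that $\La$ is unbounded in $\SO(q,\Q_p)$.
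\end{defi}

The set $\Sigma$ may be infinite. When it is finite, the spinor norm takes finitely many values on both groups, so $\Omega$ can be omitted from the definition.

\begin{theo}\label{the:primes}
For every $\varepsilon>0$ there is $N_0=N_0(q,\varepsilon)$ with the following property. Let $N\geq N_0$, and let $A\subset\SO(q,\Q)$ be a set of at least $N^{3/4+\varepsilon}$ matrices whose denominators are pairwise distinct primes at most $N$. Then either $A$ preserves a line, or it generates an arithmetic group.
\end{theo}

In the second case, if the elements of $A$ have infinite order, then $\Sigma$ is the set of their denominators, and $A$ generates a subgroup of finite index of $\SO(q,\Z[1/\Sigma])$.

\subsection{Growth of subgroups}

The \emph{exponent} of a subgroup $\La$ of $\SO(q,\Q)$ is
$$s(\La)=\limsup_{N\to\infty}\frac{\log\Card\{\la\in\La\text{ of denominator at most }N\}}{\log N}.$$
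The whole group has exponent $2$. The next theorem says that a subgroup containing more than the square root of the rational points is arithmetic.

\begin{theo}\label{the:growth}
Every subgroup $\La$ of $\SO(q,\Q)$ with $s(\La)>1$ is arithmetic.
\end{theo}

\begin{coro}\label{coro:uni}
Let $h$ be a positive definite hermitian form on $\Z[i]^2$, let $\La$ be a subgroup of $\SU(h,\Q)$ and let $\varepsilon>0$. Suppose that, for arbitrarily large $N$, it has at least $N^{2+\varepsilon}$ elements of denominator at most $N$. Then $\La$ is commensurable with $\SU(h,\Z[1/\Sigma])$ for some set $\Sigma$ of primes.
\end{coro}

\begin{rema}\label{rem:sharp}
Both exponents are optimal. The rational rotations about a rational axis form a group of exponent $1$. There are dense examples too. If $\SO(q,\Z[1/p])$ is infinite, it has exponent $1$ and contains a free subgroup of finite index lying in $\Omega$. The kernel of a map from this subgroup onto $\Z$ still has exponent $1$ \cite{Ro}, and is not arithmetic.
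\end{rema}

For groups with property (T), a discrete subgroup whose critical exponent is close to the maximum is a lattice. This is due to K. Corlette \cite{Co}, E. Leuzinger \cite{Le} and J.-F. Quint \cite{Qu}. Here every non-compact local factor is $\mathrm{PGL}_2(\Q_p)$, which has no such gap.

For products of such factors, the question is tied to that of Greenberg and Shalom on discrete groups with dense commensurator. N. Brody, D. Fisher, M. Mj and W. van Limbeek \cite{BFMV} showed that a positive answer would make every irreducible discrete subgroup of the product a lattice. Our theorems reach this conclusion unconditionally, under a counting hypothesis. Groups generated by two quaternions were studied by D. Rattaggi \cite{Ra}.

Spectral gaps have recently replaced property (T) in work on confined subgroups, on co-amenable subgroups and on the Stuck--Zimmer conjecture. We refer to U. Bader, T. Gelander and A. Levit \cite{BGL}, to S. Machado and Y. Yifrach \cite{MY}, and to \cite{SSG}. Section \ref{sec:rect} belongs to this circle of ideas. Those works deal with a fixed finite set of places. In our theorems the hypothesis is spread over an unbounded number of primes, and may supply a single matrix at each of them.

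\subsection{Notation}\label{notation}

Put $\G=\SO(q,\Q)$ and $G_p=\SO(q,\Q_p)$. There is a definite quaternion algebra $D$ over $\Q$ such that $\G=D^\times/\Q^\times$. The spinor norm $\theta\colon\G\to\Q_{>0}/\Q^{\times2}$ is induced by the reduced norm, and $\Omega$ is the image of the group $D^1$ of elements of norm one. We refer to \cite{PR} for the standard facts on these groups.

A prime $p$ is \emph{split} if $G_p\simeq\mathrm{PGL}_2(\Q_p)$. At the other primes, which are finite in number, $G_p$ is compact. For $p$ split, $G_p$ acts on a tree $\mathcal T_p$ of valency $p+1$, and a maximal order $\cO$ of $D$ determines a vertex $o_p$. Let $X$ be the set of families of vertices $x=(x_p)$ with $x_p=o_p$ for almost all $p$. Any point of $X$ comes from a maximal order, so it can serve as the base point $o$. We use the multiplicative distance
$$n(x,y)=\prod_p p^{\,d(x_p,y_p)},\qquad \|\g\|=n(o,\g o).$$
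The integers written $n$, $m$, $k$, $d$ below are products of split primes.

The ratio of $\|\g\|$ to the denominator of $\g$ is bounded above and below, and involves only a fixed finite set of primes. So $s(\La)$ can be computed with $\|\cdot\|$. We write $\us(\La)$ for the corresponding lower limit. At a split prime, the valuations of $\theta(\g)$ and $\|\g\|$ have the same parity.

The sphere $\{y: n(x,y)=n\}$ has $\psi(n)=n\prod_{p\mid n}(1+1/p)$ points. The stabilizers in $\G$ of points of $X$ are finite, of bounded order. We write $\tau(n)$ for the number of divisors of $n$.

We write $u\in[x,y]$ if $u_p\in[x_p,y_p]$ for all $p$. For each divisor $d$ of $n(x,y)$ there is exactly one such $u$ with $n(x,u)=d$. If $v$ is the median of $x,y,z$, taken in each tree, we put $(y|z)_x=n(x,v)$.

For a set $S$ of split primes, an \emph{$S$-number} is a product of elements of $S$. For a subgroup $\La$ of $\G$, we put
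$$\La_S=\{\la\in\La:\ \|\la\|\text{ is an $S$-number}\},\qquad \La_p=\La_{\{p\}}.$$
This is the subgroup fixing $o_\ell$ for all $\ell\notin S$. Finally, $\La$ is \emph{elementary} if it is finite or preserves a line of $\R^3$. Otherwise it is dense in $\SO(q,\R)$.

\subsection{The general theorem}

Theorems \ref{the:converse} and \ref{the:growth} follow from a classification of the subgroups of exponent greater than $3/4$.

\begin{theo}\label{the:main}
Let $\La$ be a subgroup of $\SO(q,\Q)$ with $s(\La)>3/4$. Then $\La$ preserves a line, or $\La$ is discrete in $G_p$ for some prime $p$, or $\La$ is arithmetic.
\end{theo}

By Remark \ref{rem:sharp}, the first two alternatives are needed. We do not claim that $3/4$ is optimal, here or in Theorem \ref{the:primes}, and we do not treat forms in more variables.

The idea is as follows. Take $r$ matrices with distinct prime denominators of size $N$. Their $r!$ products in all possible orders have the same denominator, of size $N^r$. If $r\geq N^{3/4+\varepsilon}$ and these products are mostly distinct, we get more than $n^{3/4}$ matrices with a single denominator $n$. Section \ref{sec:ent} makes a version of this precise. Section \ref{sec:rect} shows that so many matrices force arithmeticity. The applications are in Sections \ref{sec:growth} and \ref{sec:primes}, and one entropy computation is postponed to Section \ref{sec:step}.

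\section{Spectral gaps}

\subsection{The Ramanujan bound}

Let $\mathcal P_m$ be the set of pairs $(x,y)\in X^2$ with $n(x,y)=m$. The group $\G$ has finitely many orbits on it. Give each orbit the inverse of the order of its stabilizer as mass. The total mass of $\G\backslash\mathcal P_m$ is then $\psi(m)$ times that of $\G\backslash\mathcal P_1$.

Let $n$ be prime to $m$. For a function $f$ on $\G\backslash\mathcal P_m$, put
$$T_nf(x,y)=\sum_{n(x,x')=n}f(x',y'),$$
where $y'$ agrees with $x'$ at the primes dividing $n$, and with $y$ at the others.

\begin{fact}\label{ram}
If $f$ has mean zero, then $\|T_nf\|_2\leq\tau(n)\sqrt n\,\|f\|_2$.
\end{fact}

Indeed, $\G\backslash\mathcal P_m$ is a quotient of the class set of an Eichler order of level $m$, and $T_p$ is the Brandt matrix. By Eichler and Jacquet--Langlands, its eigenvalues on functions of mean zero are Hecke eigenvalues of cusp forms of weight $2$. They lie in $[-2\sqrt p,2\sqrt p]$, which is the spectrum of $\mathcal T_p$ (see \cite{Lu}). Hence $T_{p^j}$ has norm at most that of the same operator on $\ell^2(\mathcal T_p)$, which is at most $(j+1)p^{j/2}$.

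We also use the decay of matrix coefficients at one place.

\begin{fact}[Howe--Moore \cite{HM}]\label{HM}
In a unitary representation of $\SL_2(\Q_p)$ or $\mathrm{PGL}_2(\Q_p)$ with no non-zero $\SL_2(\Q_p)$-invariant vector, all matrix coefficients vanish at infinity. In particular, a proper open subgroup of $\SL_2(\Q_p)$ is compact.
\end{fact}

\subsection{Random walks modulo $m$}

An element of $D^1$ which lies in $\cO_p$ for all $p\mid m$ has a reduction in $\SL_2(\Z/m\Z)$. We say that a random element of $D^1$ is \emph{mixed modulo $m$} if it has such a reduction, and the law of this reduction is at most twice the uniform law. The \emph{lazy walk} on a finite set of generators has steps chosen uniformly among these generators, their inverses and $1$.

\begin{fact}\label{SG}
Fix finitely many elements of $D^1$ generating a Zariski dense subgroup, and an integer $M$. There are $q_0$ and $c$ such that, for $N\geq2$, the lazy walk at time $\lceil c\log N\rceil$ is mixed modulo every $m\leq N$ which is prime to $q_0$ and is not divisible by the $M$-th power of a prime.
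\end{fact}

The reductions are onto by strong approximation \cite{MVW}. Their Cayley graphs are expanders by a theorem of A. Salehi Golsefidy \cite[Theorem 1]{SG}.

\begin{fact}\label{helf}
There is an absolute constant $c$ such that, for $N$ large, the following holds. If $p\leq N$ and two elements of $D^1$ generate $\SL_2(\Z/p\Z)$, then their lazy walk at time $\lceil(\log N)^c\rceil$ is mixed modulo $p$.
\end{fact}

By H. Helfgott \cite{He}, the Cayley graph has diameter $(\log p)^{O(1)}$. Its spectral gap is at least a constant times the inverse square of the diameter \cite{DS}.

\subsection{Commensurated subgroups}

\begin{lemm}\label{lem:comm}
Let $\La$ be a non-elementary subgroup of $\G$.
\begin{enumerate}
\item The group $\La\cap\Omega$ contains a free group of rank two. In particular $s(\La)>0$.
\item For any set $S$ of split primes, $\La_S$ is finite or non-elementary.
\item If $S$ is finite, then $s(\La_S)\leq1$.
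\end{enumerate}
\end{lemm}

\begin{proof}
The group $\La$ is not virtually solvable, so it contains a free group of rank two by the Tits alternative. The squares of the generators lie in $\Omega$. Since $\|\cdot\|$ is submultiplicative, a free group has positive exponent.

The group $\La_S$ is commensurable with its conjugates in $\La$. An infinite elementary group preserves a unique line, which is then preserved by its commensurator. This proves the second point.

The last point holds because there are $N^{o(1)}$ $S$-numbers up to $N$.
\end{proof}

\section{Entropy}\label{sec:ent}

\subsection{Growth at finitely many primes}

The goal of this section is to show that, up to the unavoidable limit $1$, the exponent is already attained with finitely many primes.

\begin{prop}\label{prop:ent}
Let $\La$ be a non-elementary subgroup of $\G$. Then
$$\sup_{S\text{ finite}}\us(\La_S)=\min(s(\La),1).$$
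In particular, $\us(\La_S)=s(\La_S)$ for every finite $S$.
\end{prop}

The second assertion is the first one applied to $\La_S$, in view of Lemma \ref{lem:comm}. Note that the proposition is false for $\SO_2(\Q)$, where the left side is $0$.

All our random variables take finitely many values. We write $H$ for Shannon entropy. We use it through the following remark. Let $x\in X$, and suppose that for every $J$ there is a random element $w_J$ of $\La_S$ with
\begin{equation}\label{count}
H(w_Jx)\geq JH_0\quad\text{and}\quad\log n(x,w_Jx)\leq JL.
\end{equation}
Then $w_J$ takes at least $e^{JH_0}$ values, so $\us(\La_S)\geq H_0/L$.

Fix $0<\kappa\leq1$ and a finite set $\cM$ of integers which contains the divisors of its elements.

\begin{defi}
Let $C\geq1$. A random point $\xi$ of $X$ is \emph{$C$-regular at $x$} if
$$\PP(u\in[x,\xi])\leq C\,n(x,u)^{-\kappa}\quad\text{whenever } n(x,u)\in\cM.$$
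\end{defi}

\begin{lemm}\label{lem:mix}
Let $\sigma$ be mixed modulo every $m\in\cM$, and suppose that $x_p=o_p$ for every prime $p\in\cM$. If $\xi$ is independent of $\sigma$, then $\sigma\xi$ is $2$-regular at $x$, and $H(\sigma\xi)\geq H(\xi)$.
\end{lemm}

\begin{proof}
Fix the value of $\xi$, and let $n(x,u)=m\in\cM$. The event $u\in[x,\sigma\xi]$ is empty unless $m$ divides $n(x,\xi)$. In that case let $v\in[x,\xi]$ be at distance $m$ from $x$. The event says that $\sigma v_p=u_p$ for all $p\mid m$. The sphere of radius $m$ is the projective line over $\Z/m\Z$, on which $\SL_2(\Z/m\Z)$ is transitive. So the probability is at most $2/\psi(m)$. Finally, $H(\sigma\xi)\geq H(\sigma\xi\mid\sigma)=H(\xi)$.
\end{proof}

The next lemma says that a well-spread random matrix, applied to a regular point, creates entropy and loses little regularity. Its proof is in Section \ref{sec:step}.

\begin{lemm}\label{lem:step}
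Let $n_0$ be prime to all elements of $\cM$, and let $F\geq\max_{m\in\cM}\tau(n_0m)$. Let $x,y\in X$, and let $\g$ be a random element of $\G$ such that $n(x,\g y)\in n_0\cM$ and, for all $u\in X$,
\begin{equation}\label{spread}
\PP(u\in[x,\g y])\leq F\,n(x,u)^{-\kappa},\qquad
\PP(u\in[y,\g^{-1}x])\leq F\,n(y,u)^{-\kappa}.
\end{equation}
Let $\xi$ be independent of $\g$ and $C$-regular at $y$. Then $\g\xi$ is $F^2C$-regular at $x$, and
$$H(\g\xi)\geq H(\xi)+\kappa\,\EE\log n(x,\g y)-\frac9\kappa\log(FC).$$
If every element of $\cM$ other than $1$ is prime, $\g\xi$ is even $(C+F)$-regular at $x$.
\end{lemm}

The hypotheses are unchanged if $(\g,x,y)$ is replaced by $(\g^{-1},y,x)$.

\subsection{Proof of Proposition \ref{prop:ent}}

The upper bound is clear from Lemma \ref{lem:comm}. Let $0<\kappa<\min(s(\La),1)$. Write $s(\La)=\kappa+4\eta$ and fix an integer $M\geq1/\eta$. Lift to $D^1$ the generators of a free subgroup of rank two of $\La\cap\Omega$, and let $q_0$ be given by Fact \ref{SG}. We let $N$ tend to infinity through values for which at least $N^{\kappa+3\eta}$ elements of $\La$ satisfy $\|\g\|\leq N$.

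\medskip
\noindent\emph{Construction of a well-spread set.}
The $M$-full part of an integer is the product of its exact prime power divisors $p^j$ with $j\geq M$. Up to $N$ it takes $O(N^{1/M})$ values. So there is a set $B\subset\La$ of $\gg N^{\kappa+2\eta}$ elements with $\|\g\|\leq N$, all with the same $M$-full part $f$.

For $x,y\in X$, put
$$B(x,y)=\{\g\in B:\ \|\g\|=n(o,x)\,n(x,\g y)\,n(y,o)\}.$$
The condition means that $o,x,\g y,\g o$ lie on a geodesic in this order, in each tree. Only finitely many of these sets are non-empty. Choose $(x,y)$ maximizing
$$\big(n(o,x)\,n(o,y)\big)^\kappa\Card B(x,y).$$
Then $n(o,x)n(o,y)\leq N$. Comparing with $B(o,o)=B$ gives $\Card B(x,y)\gg N^{2\eta}$.

If $\g\in B(x,y)$ and $u\in[x,\g y]$, then $\g\in B(u,y)$ and $n(o,u)=n(o,x)n(x,u)$. By maximality, the proportion of such $\g$ in $B(x,y)$ is at most $n(x,u)^{-\kappa}$. The same holds at the other end. Thus a uniform element of $B(x,y)$ satisfies \eqref{spread} with $F=1$.

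Put $P=q_0f\,n(o,x)n(o,y)\leq q_0N^2$. For any $\varepsilon>0$, the number of integers up to $N$ whose prime factors divide $P$ is at most
$$N^\varepsilon\prod_{p\mid P}(1-p^{-\varepsilon})^{-1}\ll_\varepsilon(NP)^\varepsilon.$$
So there are a subset $A\subset B(x,y)$ of proportion $N^{-o(1)}$, an integer $n_0$ and a number $R$ such that, for every $\g\in A$,
$$R/2<n(x,\g y)\leq R,$$
and $n_0$ is the part of $n(x,\g y)$ made of primes dividing $P$. Only $O(R^2)$ elements of $\G$ satisfy $n(x,\g y)\leq R$, hence $R\geq N^{\eta-o(1)}$.

Let $\cM$ be the set of $m\leq N$ which are prime to $P$ and have $M$-full part $1$. Since $n(x,\g y)$ divides $\|\g\|$, it lies in $n_0\cM$. A uniform element of $A$ therefore satisfies the hypotheses of Lemma \ref{lem:step} with $F=N^{o(1)}$.

\medskip
\noindent\emph{The random walk.}
Fact \ref{SG} gives a random element $\sigma$, with image in $\La$, which is mixed modulo every $m\in\cM$. We have $n(x,\sigma x)\leq n(o,x)^2\|\sigma\|\leq N^{c'}$, where $c'$ does not depend on $N$. Also $x_p=o_p$ for $p\nmid P$, so Lemma \ref{lem:mix} applies.

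Fix an integer $r$. Let $w_J$ be the product of $J$ independent copies of the block
$$\g_1\g_2^{-1}\g_3\g_4^{-1}\cdots\g_{2r-1}\g_{2r}^{-1}\,\sigma,$$
where the $\g_i$ are uniform in $A$ and all factors are independent. All the $w_J$ lie in $\La_S$ for one finite set $S$, which depends on $N$.

Apply the factors to $x$ from right to left. After $\sigma$, the current point is $2$-regular at $x$. By Lemma \ref{lem:step} it is then regular alternately at $y$ and at $x$. Until the end of the block, the constant is at most $2F^{4r}=N^{o(1)}$. Each of these $2r$ steps adds at least $\kappa\log R-o(\log N)$ to the entropy. Thus \eqref{count} holds with
$$H_0=2r\kappa\log R-o(\log N),\qquad L=2r\log R+c'\log N.$$
Since $R\geq N^{\eta-o(1)}$, we obtain
$$\sup_S\us(\La_S)\geq\kappa\,\frac{2r\eta}{2r\eta+c'}.$$
It remains to let $r$ tend to infinity, and then $\kappa$ to $\min(s(\La),1)$. \qed

\section{Rectangles}\label{sec:rect}

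We now prove the following theorem. Together with Proposition \ref{prop:ent}, it gives Theorem \ref{the:main}.

\begin{theo}\label{the:gap}
Let $\La$ be a non-elementary subgroup of $\G$ which is discrete in no $G_p$. If $s(\La_S)>3/4$ for some finite set $S$, then $\La$ is arithmetic.
\end{theo}

In this section $\La$ is non-elementary. Implied constants may depend on $q$ and on the finite sets of primes under consideration.

\subsection{The rectangle inequality}

Put
$$a(n)=\Card\{\la\in\La:\|\la\|=n\},\qquad\alpha(n)=a(n)/\psi(n)\ll1,$$
$$b(d)=\max_{u\in X}\Card\{\la\in\La: n(u,\la o)=d\}.$$
Two points at distance $d$ from $u$ are at distance $k^2$ from each other, for some $k\mid d$. Hence
\begin{equation}\label{b}
b(d)\ll\psi(d)\quad\text{and}\quad b(d)\leq\sum_{k\mid d}a(k^2).
\end{equation}

If three sides of a rectangle $\sigma\la=\la'\sigma'$ belong to $\La$, so does the fourth. We count such rectangles from below by positivity, and from above by Fact \ref{ram}.

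\begin{lemm}\label{lem:rect}
Let $m$ and $n$ be coprime, with $a(m)>0$. For $k\mid m$, put $w_k=a(k^2)\,b(m/k)/a(m)^2$. There are numbers $\rho_k\geq0$, with sum $1$ and with $\rho_k\leq\min\big(w_k,\,a(k^2)/a(m)\big)$, such that
$$\alpha(n)^2\ll\sum_{k\mid m}\rho_k\,\alpha(k^2)+\frac{\tau(n)}{\sqrt n}\sum_{k\mid m}w_k.$$
\end{lemm}

\begin{proof}
Let $\sigma_1,\sigma_2$ be independent and uniform in $\{\la\in\La:\|\la\|=m\}$. Let $\rho$ be the law of $\sigma_1^{-1}\sigma_2$. It is carried by the sets $E_k=\{\sigma\in\La:\|\sigma\|=k^2\}$ for $k\mid m$. Put $\rho_k=\rho(E_k)$. Clearly $\rho(\sigma)\leq1/a(m)$.

If $\sigma=\sigma_1^{-1}\sigma_2\in E_k$, the point $\sigma_1^{-1}o$ is at distance $m$ from both $o$ and $\sigma o$. So it is at distance $m/k$ from their midpoint, and
\begin{equation}\label{rho}
\rho(\sigma)\leq b(m/k)/a(m)^2.
\end{equation}
This gives the bounds on $\rho_k$.

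Let $V=\{\la o:\la\in\La,\ \|\la\|=n\}$. When $\|\sigma\|$ is prime to $n$, write $\sigma\cdot v$ for the action of $\sigma$ on the coordinates at primes dividing $n$ only. This action preserves the sphere of radius $n$ about $o$. The function $\EE\,\mathbf 1_{\sigma_1\cdot V}$ on this sphere has sum $\Card V$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{lower}
\sum_\sigma\rho(\sigma)\Card(V\cap\sigma\cdot V)\geq\frac{(\Card V)^2}{\psi(n)}\gg\psi(n)\alpha(n)^2.
\end{equation}

Let $f_k$ be the characteristic function of the union of the $\G$-orbits of the pairs $(o,\sigma o)$, for $\sigma\in E_k$. Let $\sigma\in E_k$, and let $\la'o=\sigma\cdot\la o$ be a point of $V\cap\sigma\cdot V$. The point $\sigma\la o$ agrees with $\la'o$ at the primes dividing $n$, and with $\sigma o$ at the others. So the pair $(\la'o,\sigma\la o)$ occurs in the sum defining $T_nf_k(o,\sigma o)$. It is the image under $\la'$ of $(o,\sigma'o)$, where $\sigma'=\la'^{-1}\sigma\la\in E_k$. Therefore
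$$\Card(V\cap\sigma\cdot V)\leq T_nf_k(o,\sigma o).$$

Write $f_k=c_k+f_k^0$, with $c_k$ constant and $f_k^0$ of mean zero. Then $c_k\ll\alpha(k^2)$ and $\|f_k^0\|_2^2\leq a(k^2)$. Each orbit has mass $\gg1$, and contains $(o,\sigma o)$ for $O(1)$ elements $\sigma$. By Cauchy--Schwarz and Fact \ref{ram},
$$\sum_{\sigma\in E_k}|T_nf_k^0(o,\sigma o)|\ll a(k^2)^{1/2}\|T_nf_k^0\|_2\leq\tau(n)\sqrt n\,a(k^2).$$
By \eqref{rho}, the contribution of $E_k$ to the left side of \eqref{lower} is thus
$$\ll\psi(n)\rho_k\alpha(k^2)+\tau(n)\sqrt n\,w_k.$$
Sum over $k$ and divide by $\psi(n)$.
\end{proof}

\subsection{From exponent $3/4$ to a lattice}

Let $S$ be finite. There are only $Z^{o(1)}$ $S$-numbers up to $Z$. So if $0<\kappa<\us(\La_S)$, then for every large $Z$ there is an $S$-number $n\leq Z$ with $a(n)\geq Z^\kappa$. Recall that $\us(\La_S)=s(\La_S)$, by Proposition \ref{prop:ent}.

\begin{lemm}\label{lem:jump}
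Let $S$ and $Q$ be disjoint finite sets of split primes. If $s(\La_S)>3/4$ and $s(\La_Q)>0$, then $s(\La_Q)=1$.
\end{lemm}

\begin{proof}
Suppose that $\delta=s(\La_Q)<1$. Let $m$ tend to infinity through $Q$-numbers with $a(m)=m^{\delta+o(1)}$. For $k\mid m$ we have $a(k^2)\leq k^{2\delta}m^{o(1)}$. By \eqref{b}, also $b(m/k)\leq(m/k)^{2\delta}m^{o(1)}$. Hence $\sum_kw_k\leq m^{o(1)}$.

If $k\leq m^{1/4}$, then $\rho_k\leq a(k^2)/a(m)\leq m^{-\delta/2+o(1)}$. If $k>m^{1/4}$, then $\alpha(k^2)\leq m^{-(1-\delta)/2+o(1)}$. Put $Z=m^{\min(\delta,1-\delta)/2}$. For every $S$-number $n\leq Z$, Lemma \ref{lem:rect} gives
$$\sqrt n\,\alpha(n)^2\leq Z^{-1/2+o(1)}+Z^{o(1)}.$$
Now fix $\kappa$ with $3/4<\kappa<s(\La_S)$, and choose $n\leq Z$ with $a(n)\geq Z^\kappa$. The left side is $\gg a(n)^2n^{-3/2}\geq Z^{2\kappa-3/2}$. This is a contradiction.
\end{proof}

\begin{lemm}\label{lem:lattice}
If $s(\La_p)>3/4$ and $\La$ is not discrete in $G_p$, then $\La_p$ is a lattice in $G_p$.
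\end{lemm}

\begin{proof}
The stabilizer of $o_p$ in $\La$ is infinite. By Lemma \ref{lem:comm}, it contains a free group of rank two. So there is a finite set $Q$, not containing $p$, with $s(\La_Q)>0$. Lemma \ref{lem:jump} gives $s(\La_Q)=1$. Applied again with the two sets exchanged, it gives $s(\La_p)=1$.

We claim that there is $\beta_0\in(0,1)$ with the following property. If $0<\beta\leq\beta_0$, and $m\geq\beta^{-10}$ is a power of $p$ with $\alpha(m)\geq\beta$, then $\alpha(m')\geq\beta^{1/2}$ for some power $m'>m$ of $p$.

To see this, use the trivial bounds $a(k^2)\ll k^2$ and $b(m/k)\ll m/k$. They give $w_k\ll\beta^{-2}k/m$, so
$$\sum_{k\mid m}w_k\ll\beta^{-2},\qquad\sum_{k\leq\sqrt m}\rho_k\ll\beta^{-2}m^{-1/2}\leq\beta^3.$$
Put $Z=\beta^{-10}$. If $\beta_0$ is small, there is a $Q$-number $n\leq Z$ with $a(n)\geq Z^{99/100}$. Then $\alpha(n)\gg\beta^{1/10}$. Moreover $n\gg Z^{99/100}$, so $\tau(n)/\sqrt n\ll\beta^4$. Lemma \ref{lem:rect} becomes
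$$\beta^{1/5}\ll\max_{k\mid m,\ k>\sqrt m}\alpha(k^2)+\beta^2.$$
This proves the claim when $\beta_0$ is small enough.

Since $s(\La_p)=1$, the claim applies to some large $m$ with $\beta=m^{-1/10}$. It then applies to $m'$ with $\min(\beta^{1/2},\beta_0)$ in place of $\beta$, and so on. We conclude that $\alpha(p^j)\geq\beta_0$ for infinitely many $j$.

The group $\La_p$ is discrete in $G_p$. Let $K$ be the stabilizer of $o_p$ in $G_p$, and let $f\in L^2(\La_p\backslash G_p)$ be the characteristic function of $\La_pK$. If $d(o_p,go_p)=j$, then $\langle g.f,f\rangle/\|f\|_2^2$ is the proportion of the sphere of radius $j$ which lies in $\La_po_p$. So this coefficient does not vanish at infinity. By Fact \ref{HM}, there is a non-zero $\SL_2(\Q_p)$-invariant vector. As the image of $\SL_2(\Q_p)$ is normal and of finite index in $G_p$, the quotient $\La_p\backslash G_p$ has finite volume.
\end{proof}

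\subsection{Reduction to one prime}

The next lemma uses the classical relation between Poincar\'e series and the spectrum \cite{Su}.

\begin{lemm}\label{lem:one}
If $S$ is finite and $s(\La_S)>3/4$, then $s(\La_p)>3/4$ for some $p\in S$ and some choice of the base point.
\end{lemm}

\begin{proof}
Fix $3/4<t<t'<s(\La_S)$, and suppose that the conclusion fails. On $\La\backslash X$, give each orbit the inverse of the order of its stabilizer as mass. For $p\in S$, let
$$K_pf(z)=\sum_yn(z,y)^{-t'}f(y),$$
where $y$ runs through the points which agree with $z$ away from $p$.

The space $L^2(\La\backslash X)$ is an orthogonal sum of spaces $L^2(\Delta\backslash\mathcal T_p)$, on each of which $K_p$ acts by a symmetric kernel. Here $\Delta$ is the group $\La_p$ for some base point $x$. By assumption, the positive $\Delta$-invariant function
$$\varphi(z)=\sum_{\la\in\Delta}p^{-t\,d(z,\la x_p)}$$
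on $\mathcal T_p$ is finite. Sorting the vertices $y$ by their projection on $[z,w]$, we find
$$\sum_yp^{-t'd(z,y)-t\,d(y,w)}\leq p^{-t\,d(z,w)}\sum_{i\geq0}p^{-(t'-t)i}\sum_{j\geq0}2p^{(1-t-t')j}=C_p\,p^{-t\,d(z,w)}.$$
So $K_p\varphi\leq C_p\varphi$, with $C_p$ independent of $\Delta$. By the Schur test, $K_p$ is bounded on $L^2(\La\backslash X)$.

Apply $\prod_{p\in S}K_p$ to the characteristic function of $\La o$, and evaluate at $o$. We obtain $\sum_{\la\in\La_S}\|\la\|^{-t'}<\infty$, contrary to the choice of $t'$.
\end{proof}

\subsection{Proof of Theorem \ref{the:gap}}

By Lemmas \ref{lem:one} and \ref{lem:lattice}, we may assume that $\La_p$ is a lattice in $G_p$. It then has finite index in the discrete group $\G_p$. The rest is a standard use of strong approximation (compare \cite{Ve,BFMV}).

Let $\tilde\La$ be the inverse image of $\La$ in $D^1$. It contains a subgroup of finite index of $\cO[1/p]^1$. By strong approximation, $\cO[1/p]^1$ is dense in $U=\prod_{\ell\neq p}\cO_\ell^1$. So the closure $L$ of $\tilde\La$ in the restricted product $\prod'_{\ell\neq p}D^1_\ell$ is open. It is normalized by $\La$.

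Let $\Sigma$ be the set of primes at which $\La$ is unbounded. For $\ell\in\Sigma\setminus\{p\}$, the open subgroup $L\cap D_\ell^1$ has unbounded normalizer in $G_\ell$. A compact open subgroup fixes a non-empty finite set of vertices, so it has bounded normalizer. By Fact \ref{HM}, $L$ therefore contains $D^1_\ell$.

For $\ell\notin\Sigma$, the projection of $L$ to $D_\ell^1$ is bounded. For almost all such $\ell$ it contains the maximal compact subgroup $\cO_\ell^1$, and so is equal to it. Thus $L$ is the product of $\prod'_{\ell\in\Sigma\setminus\{p\}}D_\ell^1$ and a compact open subgroup of $\prod'_{\ell\notin\Sigma}D^1_\ell$. Hence $D^1\cap L$ is commensurable with $\cO[1/\Sigma]^1$.

Finally, $\tilde\La$ is dense in $L$, so $D^1\cap L=\tilde\La\,(D^1\cap L\cap U)$. Since $\tilde\La\cap U$ has finite index in $D^1\cap U=\cO[1/p]^1$, the group $\tilde\La$ has finite index in $D^1\cap L$. It is therefore commensurable with $\cO[1/\Sigma]^1$, hence with the inverse image of $\SO(q,\Z[1/\Sigma])$. This proves Theorems \ref{the:gap} and \ref{the:main}. \qed

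\section{The case of large exponent}\label{sec:growth}

\begin{proof}[Proof of Theorem \ref{the:growth}]
By Theorem \ref{the:main}, it is enough to show that its first two alternatives imply $s(\La)\leq1$.

Suppose that $\La$ is infinite and discrete in $G_p$. Then $p$ is split, and $o_p$ has finite stabilizer in $\La$. If $\|\la\|\leq N$, the vertex $\la o_p$ lies in a ball of $\mathcal T_p$ with $O(N)$ vertices. So $s(\La)\leq1$.

Suppose that $\La$ is infinite and preserves a line. A subgroup of index at most two then lies in $E^\times/\Q^\times$, for an imaginary quadratic field $E\subset D$. Each of its elements is represented by a primitive element $z$ of $E\cap\cO$. The reduced norm of $z$ is $O(\|z\|)$. There are $O(N)$ elements of $E\cap\cO$ of norm $O(N)$, so again $s(\La)\leq1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:uni}]
The $\Q$-span of $\SU(h,\Q)$ is a definite quaternion algebra $D$, and $\SU(h,\Q)=D^1$. Take for $q$ the reduced norm on the elements of trace zero of $\cO$. If $z\in D^1$ has denominator $d$, then $\|z\|\asymp d^2$. So the image of $\La$ in $\SO(q,\Q)$ has exponent at least $1+\varepsilon/2$. By Theorem \ref{the:growth}, $\La$ is commensurable with some $\cO[1/\Sigma]^1$, hence with $\SU(h,\Z[1/\Sigma])$.
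\end{proof}

\section{The case of prescribed denominators}\label{sec:primes}

\subsection{Prime denominators}

In Theorem \ref{the:primes} the group varies with $N$, so Fact \ref{SG} is not available. We use Fact \ref{helf}, which is uniform in the generators but needs a longer walk. We can afford this because, for prime denominators, the regularity constant grows only linearly.

\begin{proof}[Proof of Theorem \ref{the:primes}]
We may assume that $\varepsilon<1/4$. Put $\kappa=3/4+\varepsilon/2$. Let $\La$ be generated by $A$, and suppose that it preserves no line. For all but $O(1)$ elements $\g\in A$, the denominator $p_\g$ is a split prime greater than $5$, and $\|\g\|/p_\g$ is a bounded integer prime to all these denominators. Call these elements \emph{good}.

\medskip
\noindent\emph{Elements of infinite order.}
A good element, or a product of two distinct good elements, has spinor norm of odd valuation at a prime greater than $5$. The possible finite orders in $\G$ are $1,2,3,4,6$. Elements of order $1,3,4,6$ have spinor norm $1,1,2,3$. So our elements have order $2$ or infinite order.

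Two distinct half-turns whose product is a half-turn have orthogonal axes, and there are no four pairwise orthogonal axes. Hence, among any four good elements and their pairwise products, there is one of infinite order. For any prime $p$, we can choose it in $\SO(q,\Z_p)$. Thus $\La$ is non-elementary and discrete in no $G_p$.

\medskip
\noindent\emph{Generation modulo $p$.}
Fix such an element $g$ of infinite order, and an element $\g_0\in A$ which moves its axis. Lift $g^2$ and $\g_0g^2\g_0^{-1}$ to elements $g_1,g_2$ of $D^1$. They lie in $\frac1e\cO$ for an integer $e\leq N^{O(1)}$. Rotations of infinite order with distinct axes do not commute, and the only element of trace $2$ in $D^1$ is $1$. So
$$t=\operatorname{tr}\,[g_1^{60},g_2^{60}]-2$$
is a non-zero rational number, with numerator of size $N^{O(1)}$.

Let $p>5$. By Dickson's classification, a proper subgroup of $\SL_2(\Z/p\Z)$ lies in a Borel subgroup, or normalizes a torus, or has projective image $A_4$, $S_4$ or $A_5$. In each case a commutator of sixtieth powers has trace $2$. So $g_1$ and $g_2$ generate $\SL_2(\Z/p\Z)$ for all but $O(\log N)$ split primes $p$.

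\medskip
\noindent\emph{The random walk.}
By the pigeonhole principle, for $N$ large there is a set $A_1$ of at least $N^\kappa$ good elements, with numbers $n_0=O(1)$ and $R$, such that for every $\g\in A_1$:
\begin{itemize}
\item $\|\g\|=n_0p_\g$ and $R/2<\|\g\|\leq R$;
\item $g_1$ and $g_2$ generate $\SL_2(\Z/p_\g\Z)$.
\end{itemize}
The $p_\g$ are distinct, so $R\geq N^\kappa$. Let $\cM$ consist of $1$ and these primes, and let $\g$ be uniform in $A_1$.

The events $u\in[o,\g o]$ and $u\in[o,\g^{-1}o]$ are empty if $n(o,u)>n_0N$. They have probability at most $N^{-\kappa}$ unless $n(o,u)$ divides $n_0$. So Lemma \ref{lem:step} applies with $x=y=o$ and $F=O(1)$.

Let $\sigma$ be the walk on $g_1,g_2$ given by Fact \ref{helf}. It is mixed modulo all elements of $\cM$, and $\log\|\sigma\|\ll(\log N)^{c+1}$. Put $r=\lceil(\log N)^{c+1}\rceil$. Let $w_J$ be a product of $J$ independent blocks $\g_1\cdots\g_r\,\sigma$, with independent $\g_i$ uniform in $A_1$. By Lemmas \ref{lem:mix} and \ref{lem:step}, the regularity constant within a block is at most $2+rF=N^{o(1)}$. So \eqref{count} holds with
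$$H_0=r\big(\kappa\log R-o(\log N)\big),\qquad L=r\big(\log R+O(1)\big),$$
uniformly in $A$. Hence $s(\La_S)\geq\kappa-o(1)>3/4$ for some finite $S$, when $N\geq N_0(q,\varepsilon)$. Theorem \ref{the:gap} concludes the proof.
\end{proof}

\subsection{Application to the canonical form}

Let $q=x_1^2+x_2^2+x_3^2$. Then $D$ is the Hamilton algebra, and the split primes are the odd ones. With the Hurwitz order as base point, $\|\g\|$ is exactly the denominator of $\g$.

\begin{proof}[Proof of Theorem \ref{the:converse}]
We have $s(\La)\geq1$. For each $p$, infinitely many $\g_n$ lie in $\SO_3(\Z_p)$, so $\La$ is not discrete in $G_p$.

Suppose that $\La$ preserves a line. Then a subgroup of index at most two lies in $E^\times/\Q^\times$, for a quadratic field $E$. At almost all primes inert in $E$, every element of $\theta(\La)$ has even valuation. This is false, since $\theta(\g_p)$ is $p$ or $2p$.

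By Theorem \ref{the:main}, $\La$ is arithmetic. The elements $\g_{p^j}$ show that it is unbounded at every odd prime. So $\La\cap\Omega$ has finite index in $\Omega$. Moreover $\theta(\La)$ contains $p$ or $2p$ for almost every prime $p$, so it has finite index in $\Q_{>0}/\Q^{\times2}$. Hence $\La$ has finite index in $\G$.

We turn to equidistribution. By a theorem of G. Margulis \cite[Chapter 9]{PR}, every non-central normal subgroup of $D^1$ is open for the $2$-adic topology. So $\La$ contains $\Omega\cap W$, for some open normal subgroup $W$ of $G_2$ contained in the image of $D_2^1$. Put $U=W\times\prod_{p\text{ odd}}\SO_3(\Z_p)$.

Let $\la\in\La$ and $\g\in\G\cap U\la U$. The spinor norm of $\la^{-1}\g$ has even valuation at every prime, so $\la^{-1}\g\in\Omega$. This element also lies in $W$. Hence $\g\in\La$.

Let $H_n$ be the union of the sets $U\la U$, for $\la\in\La$ of denominator $n$. We have shown that $\G\cap H_n$ is exactly the set of matrices of denominator $n$ in $\La$. The $H_n$ are compact, bi-$U$-invariant and pairwise disjoint, and they meet $\G$ for large odd $n$. For any such sequence, the sets $\G\cap H_n$ equidistribute in $\SO_3(\R)$ by \cite[Th\'eor\`eme 3.1]{Gu}.
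\end{proof}

\section{The entropy of one step}\label{sec:step}

It remains to prove Lemma \ref{lem:step}. As usual for random walks \cite{KV}, we read the gain of entropy as a mutual information: with $Z=\g\xi$, we have $H(Z)-H(\xi)=I(\g;Z)$. We have no control on $\xi$ at the primes dividing $n_0$. So we introduce the point $Z^*$ which agrees with $\g y$ at those primes, and with $Z$ at the others.

\begin{proof}[Proof of Lemma \ref{lem:step}]
\emph{Regularity.} Let $u$ satisfy $n(x,u)=dm$, with $d\mid n_0$ and $m\in\cM$. We claim that
\begin{equation}\label{reg}
\PP(u\in[x,Z^*])\leq F^2C\,n(x,u)^{-\kappa}.
\end{equation}
Suppose that $u\in[x,Z^*]$, and let $v$ be the median of $x$, $u$ and $\g y$. Then $v_p=u_p$ for $p\mid n_0$. So $n(v,u)$ divides $m$, and there are at most $F$ possibilities for $v\in[x,u]$.

Let $w\in[\g y,u]$ be the point with $n(\g y,w)=n(v,u)$. At a prime dividing $n(v,u)$, the vertex $u_p$ lies on $[x_p,Z_p]$ but not on $[x_p,\g y_p]$. It therefore lies on $[\g y_p,Z_p]$. Hence $w\in[\g y,Z]$, that is, $\g^{-1}w\in[y,\xi]$.

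The points $v$ and $w$ depend only on $\g$. Given $\g$, the last event has probability at most $C\,n(v,u)^{-\kappa}$. Each value of $v$ has probability at most $F\,n(x,v)^{-\kappa}$, by \eqref{spread}. Summing over $v$ gives \eqref{reg}.

For $d=1$, the conditions $u\in[x,Z]$ and $u\in[x,Z^*]$ are the same, so $Z$ is $F^2C$-regular at $x$. If moreover $m$ is prime, there are only two terms. The term $v=x$ is at most $Cm^{-\kappa}$, and the term $v=u$ is at most $Fm^{-\kappa}$. This gives the constant $C+F$.

\medskip
\noindent\emph{Cancellation.} The integer $(x|Z)_{\g y}=(\g^{-1}x|\xi)_y$ divides $n(x,\g y)$. Write it as $c_0c_1$, with $c_0\mid n_0$ and $c_1\in\cM$. Given $\xi$, sum the second inequality of \eqref{spread} over the points $u\in[y,\xi]$ with $n(y,u)\mid n_0$. This gives $\EE\,c_0^\kappa\leq F^2$. Given $\g$, sum the regularity bound for $\xi$ over the points $u\in[y,\g^{-1}x]$ with $n(y,u)\in\cM$. This gives $\EE\,c_1^\kappa\leq FC$. By Jensen's inequality,
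\begin{equation}\label{cancel}
\kappa\,\EE\log c_0\leq2\log F,\qquad\kappa\,\EE\log c_1\leq\log(FC).
\end{equation}

At the primes dividing $n_0$, the median of $x,\g y,Z$ is determined by $Z$ and $c_0$, and $\g y$ is at distance $c_0$ from it. So, given $Z$ and $c_0$, the point $Z^*$ takes at most $\psi(c_0)\leq c_0^2$ values. Since $c_0$ takes at most $F$ values,
\begin{equation}\label{star}
H(Z^*\mid Z)\leq\log F+2\,\EE\log c_0\leq(1+4/\kappa)\log F.
\end{equation}

\medskip
\noindent\emph{Information.} Let $\g'$ be a copy of $\g$ independent of $(\g,\xi)$. The mutual information $I(\g;Z^*)$ is the relative entropy of the law of $(\g,Z^*)$ with respect to that of $(\g',Z^*)$. The Gibbs variational inequality gives
$$I(\g;Z^*)\geq\EE\log(\g y|Z^*)_x^\kappa-\log\EE\,(\g'y|Z^*)_x^\kappa.$$
In the first term, $(\g y|Z^*)_x=n(x,\g y)/c_1$. For the second, fix $\g'$ and sum \eqref{reg} over the at most $F$ points of $[x,\g'y]$. We get $\EE\,(\g'y|Z^*)_x^\kappa\leq F^3C$. With \eqref{cancel},
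$$I(\g;Z^*)\geq\kappa\,\EE\log n(x,\g y)-4\log F-2\log C.$$
Finally $I(\g;Z)\geq I(\g;Z^*)-H(Z^*\mid Z)$. The lemma follows from \eqref{star}, since $5+4/\kappa\leq9/\kappa$.
\end{proof}

\end{document}
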